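\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ad}{\mathsf{AD}}
\newcommand{\zf}{\mathsf{ZF}}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\dc}{\mathsf{DC}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\conc}{{}^\smallfrown}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\df}{\dim_{\mathrm F}}
\newcommand{\dH}{\dim_{\mathrm H}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Det}{Det}

\title{Fourier Dimension Regularity Is Equivalent to Determinacy}
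\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Crone, Fishman and Jackson showed that under $\ad$ the Hausdorff dimension of every subset of $\R^d$ is approximated by its compact subsets. This is the case $\theta=1$ of a statement about the Fourier spectrum, which runs from Fourier dimension at $\theta=0$ to Hausdorff dimension at $\theta=1$. We introduce a game which proves the whole statement: under $\ad$, every set is contained in a $G_\delta$ set with the same Fourier spectrum. We then prove the converse for every $\theta<1$. In particular, over $\zf+\dc$, the axiom of determinacy is equivalent to the assertion that every set of reals is contained in a Borel set of the same Fourier dimension. The equivalence is local. For analytic sets the assertion holds if and only if every real has a sharp. For Borel sets, the existence of such a $G_\delta$ superset is a theorem of $\zfc$ which is not provable in Zermelo set theory.
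\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Measure, category and dimension each come with a regularity property, which says that the size of a set is witnessed by a simply definable set. The axiom of determinacy $\ad$ implies these properties for all sets of reals, but the familiar ones are much weaker than determinacy. Their games can be unfolded, so the analytic case needs no hypothesis at all (see \cite{Kechris}). All sets are measurable and have the Baire property in Solovay's model \cite{Solovay}, which requires only an inaccessible cardinal. In this paper we show that the regularity property belonging to Fourier dimension is different: it is equivalent to $\ad$.

For Hausdorff dimension $\dH$, the regularity property of a set $A$ is that $\dH A$ is the supremum of the dimensions of the compact subsets of $A$. Besicovitch and Davies proved this for analytic sets (see \cite{Rogers}). Crone, Fishman and Jackson \cite{CFJ} proved it for all sets under $\ad$, by unfolding a variant of the dimension game of Das, Fishman, Simmons and Urba\'nski \cite{DFSU}. Peng, Wu and Yu \cite{PWY} derived it from strong Turing determinacy, and Slaman showed that it fails for a coanalytic set if $V=L$ (see \cite{PWY}).

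Hausdorff dimension is one end of a scale of dimensions. Write $\jp{\xi}=(1+|\xi|^2)^{1/2}$. For $s\in\R$, $0\le\theta\le1$ and a finite signed measure $\mu$ on $\R^d$, let
\[
\|\mu\|_{s,\theta}=\big\|\jp{\xi}^{(s-d\theta)/2}\,\widehat\mu(\xi)\big\|_{L^{2/\theta}(\R^d)},
\qquad
\|\mu\|_s=\|\mu\|_{s,0}=\sup_\xi\,\jp{\xi}^{s/2}|\widehat\mu(\xi)|.
\]
For any $A\subseteq\R^d$, let $\mathcal M(A)$ be the set of nonzero finite Borel measures whose support is a compact subset of $A$. Put
\[
\df^\theta A=\sup\{s\in(0,d]: \|\mu\|_{s,\theta}<\infty\text{ for some }\mu\in\mathcal M(A)\},
\]
with $\sup\emptyset=0$. Then $\df A=\df^0A$ is the \emph{Fourier dimension} of $A$, as defined in \cite{Mattila,MV} and called compact Fourier dimension in \cite{EPS}. The function $\theta\mapsto\df^\theta A$ is Fraser's \emph{Fourier spectrum} \cite{Fraser}.

These dimensions are inner regular by definition, so the question is whether they are also outer regular. Is $A$ contained in a Borel set, or a $G_\delta$ set, of the same dimension? At $\theta=1$ this is the question answered in \cite{CFJ}. Indeed, Frostman's lemma gives $\df^1B=\dH B$ for Borel $B$, and every set lies in a $G_\delta$ set of the same Hausdorff dimension. So $A$ has a $G_\delta$ superset with the same $\df^1$ exactly when $\dH A$ is approximated by compact subsets. At $\theta=0$ there is no definition by coverings to supply a superset, and the dimension is not even finitely stable \cite{EPS}. Marcone and Valenti \cite{MV} studied its descriptive complexity on closed sets. We have not found the question of outer regularity treated in the literature, even for Borel sets.

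Throughout, $\Gamma$ is the class of Borel sets, one of the classes $\bS^1_n$, $\bP^1_n$, or the class of all sets. We write $\Det(\Gamma)$ for the determinacy of all games on $\omega$ with payoff in $\Gamma$.

\begin{theorem}[$\zf+\dc$]\label{thm:main}
For every $d\ge1$ the following are equivalent.
\begin{enumerate}
\item $\Det(\Gamma)$.
\item Every $A\subseteq\R^d$ in $\Gamma$ is contained in a $G_\delta$ set $G$ such that $\df^\theta G=\df^\theta A$ for all $\theta\in[0,1]$.
\item There is a $\theta\in[0,1)$ such that every $A\subseteq\R^d$ in $\Gamma$ is contained in a Borel set $G$ with $\df^\theta G=\df^\theta A$.
\item Every $A\subseteq\R^d$ in $\Gamma$ with $\df A=0$ is contained in a Borel set $G$ with $\df G<d$.
\end{enumerate}
\end{theorem}

Thus the regularity theorem of \cite{CFJ} extends to the whole spectrum, and at every other point of the spectrum it reverses. Taking complements, $\ad$ is equivalent to the following statement: \emph{if a set of reals meets every compact set of positive Fourier dimension, then so does one of its $\sigma$-compact subsets.} The same statement for projective sets is equivalent to projective determinacy. By the theorems of Martin \cite{Martin70} and Harrington \cite{Harrington}, analytic sets satisfy (2) if and only if every real has a sharp. So no unfolding argument in $\zfc$ can prove (2) for analytic sets. For Borel sets, (2) follows from Borel determinacy \cite{Martin75}, and this use of higher set theory cannot be avoided (Remark~\ref{rem:zermelo}). Earlier reversals of this general kind include the equivalence of analytic determinacy with the Borel isomorphism of all non-Borel analytic sets \cite{Harrington,Steel}, and Woodin's equivalence of $\ad$ with Turing determinacy in $L(\R)$ (see \cite{PWY}).

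In Section~\ref{sec:game} we introduce a game in which one player names a measure very quickly while the other slowly names a point of its support. It applies to any separable space of measures on which smooth functions act by multiplication, and it yields (1)$\Rightarrow$(2). In Section~\ref{sec:digits} we code an arbitrary game into a subset of $\R^d$. One player acts through sparse digits of the coordinate $x_1$ and the other through sparse digits of $|x|^2$. Fourier decay leaves the first kind of digit free, while the second kind can be prescribed without losing any Fourier dimension. In Section~\ref{sec:app} we show that if one only asks the measure to give $A$ full mass, as in \cite{EPS}, then the analytic case becomes provable in $\zfc$.

Several ideas have precedents. Games in which a strategy produces a compact set were used by Debs and Saint Raymond \cite{DSR96}, and games characterizing measure appear in \cite{Martin98,CFJSS}. M\'ath\'e has announced an outer regularity theorem of a similar flavor for purely unrectifiable sets (see \cite{MP}). Building a measure by successive smooth multiplications, each of which hardly changes the Fourier transform, goes back at least to Kaufman \cite{Kaufman}. Sparse digit restrictions were used in \cite{EPS} to destroy Fourier decay.

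We work in $\zf+\dc$. Measures are finite and nonnegative unless called signed, and an integrable function is identified with the signed measure having that density. We write $e(t)=e^{2\pi it}$ and $\widehat\mu(\xi)=\int e(-x\cdot\xi)\,d\mu(x)$. For $g\in C_c^\infty(\R^d)$ and $r\ge0$, let
\[
w_r(g)=2^{r/2}\int|\widehat g(\eta)|\jp{\eta}^r\,d\eta .
\]
For a closed cube $X$, let $P_{s,\theta}(X)$ be the set of measures on $X$ with $\|\mu\|_{s,\theta}<\infty$. When $\theta=0$ we require in addition that $\jp{\xi}^{s/2}\widehat\mu(\xi)\to0$ as $|\xi|\to\infty$. The following facts are standard (for (ii), compare \cite{Fraser,CFdO}), and we give the short proof.

\begin{lemma}\label{lem:basic}
Let $s\in\R$, $\theta\in[0,1]$ and $a=(s-d\theta)/2$.
\begin{enumerate}
\item[(i)] For signed $\mu$ and $g\in C_c^\infty(\R^d)$ we have $\|g\mu\|_{s,\theta}\le w_{|a|}(g)\|\mu\|_{s,\theta}$. If $\mu$ is supported in $X$, then $|\mu(X)|\le C\|\mu\|_{s,\theta}$, with $C$ independent of $\mu$.
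\item[(ii)] If $\theta\le\theta'\le1$, then $\df^\theta A\le\df^{\theta'}A\le\df^\theta A+d(\theta'-\theta)$ for every $A$.
\item[(iii)] $P_{s,\theta}(X)$ is complete, separable, and closed under multiplication by nonnegative smooth functions. For $t>s$ and $L<\infty$, the measures on $X$ with $\|\mu\|_{t,\theta}\le L$ form a compact subset of it.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\widehat{g\mu}=\widehat g*\widehat\mu$ and $\jp{\xi}^a\le2^{|a|/2}\jp{\eta}^{|a|}\jp{\xi-\eta}^a$. Young's inequality now gives the first part of (i). If $\mu$ is supported in $X$, take $g=1$ on $X$. The same argument gives
\begin{equation}\label{eq:bern}
\|\jp{\xi}^a\widehat\mu\|_{q}\le C\|\jp{\xi}^a\widehat\mu\|_{p}\qquad(2\le p\le q\le\infty).
\end{equation}
The case $q=\infty$ bounds $\mu(X)=\widehat\mu(0)$.

By \eqref{eq:bern}, $\|\mu\|_{s-d(\theta'-\theta),\theta}\le C\|\mu\|_{s,\theta'}$. By H\"older's inequality, $\|\mu\|_{s,\theta'}\le C\|\mu\|_{t,\theta}$ whenever $s<t$. These two bounds prove (ii).

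The map $\mu\mapsto\jp{\xi}^a\widehat\mu$ embeds $P_{s,\theta}(X)$ isometrically in $L^{2/\theta}$, or in $C_0$ if $\theta=0$. This gives separability. Closure under multiplication follows from (i), together with dominated convergence if $\theta=0$. A norm bounded sequence has bounded masses, so it has a weak* convergent subsequence, along which the Fourier transforms converge locally uniformly. This gives completeness. It also gives compactness, since the bound $\|\mu\|_{t,\theta}\le L$ passes to the limit and implies that the region $|\xi|>R$ contributes at most $LR^{(s-t)/2}$ to $\|\mu\|_{s,\theta}$.
\end{proof}

\section{The support game}\label{sec:game}

Fix a closed cube $X\subseteq\R^d$. We describe the game in a generality which will be needed again in Section~\ref{sec:app}.

\begin{definition}
Let $E$ be a real normed space which is a module over $C^\infty(X)$, with each $g$ acting as a bounded operator, whose norm we denote by $\|g\|$. A \emph{cone} is a complete separable set $P\subseteq E$, together with an assignment of a measure $\mu_T$ on $X$ to each $T\in P$, such that
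\begin{itemize}
\item $0\in P$, and $P$ is closed under addition and under multiplication by smooth $g\ge0$;
\item $\mu_{S+T}=\mu_S+\mu_T$, and $\mu_{gT}=g\mu_T$ for smooth $g\ge0$;
\item $T\mapsto\mu_T(X)$ is continuous.
\end{itemize}
We write $\supp T=\supp\mu_T$ and $P(A)=\{T\in P:\supp T\subseteq A\}$.
\end{definition}

By Lemma~\ref{lem:basic}, $P_{s,\theta}(X)$ is a cone, with $\mu_T=T$.

Fix a cone $P$ and a countable dense set $D\subseteq P$. For each $n$, fix nonnegative functions $\varphi_{n,i}\in C^\infty(X)$, $i<k_n$, which have sum $1$ and supports of diameter at most $2^{-n}$. Let $W_n=\prod_{j<n}\{0,\dots,k_j-1\}$. For $u\in W_n$ put
\[
\psi_u=\prod_{j<n}\varphi_{j,u(j)},\qquad X_u=\supp\psi_u,\qquad Z_u=\{T\in P:\psi_u\mu_T=0\}.
\]
Then $\psi_\emptyset=1$, $\sum_i\psi_{u\conc i}=\psi_u$ and $X_{u\conc i}\subseteq X_u$. For each $\epsilon>0$, fix a decreasing sequence of positive numbers $\delta_n$ such that
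\begin{equation}\label{eq:delta}
\delta_0+\sum_n2\delta_n\sum_{u\in W_{n+1}}\|\psi_u\|<\epsilon .
\end{equation}

\begin{definition}
Let $A\subseteq X$, $T_0\in D$ and $\epsilon>0$. The \emph{support game} $G(A,T_0,\epsilon)$ is played as follows:
\[
\begin{array}{c|ccccccc}
\I& &T_1& &T_2& &T_3&\cdots\\
\II&i_0& &i_1& &i_2& &\cdots
\end{array}
\]
Player $\II$ must play $i_n<k_n$. Player $\I$ must play $T_{n+1}\in D$ with $\|T_{n+1}-T_n\|<\delta_n$. Let $u_n=(i_0,\dots,i_{n-1})$. Player $\II$ wins if and only if both of the following hold.
\begin{itemize}
\item $\dist(T_n,Z_{u_n})\ge\delta_n$ for every $n\ge0$.
\item The unique point of $\bigcap_nX_{u_n}$, called the \emph{outcome}, is not in $A$.
\end{itemize}
\end{definition}

\begin{remark}
If $X_u$ is empty then $Z_u=P$, so the first condition guarantees that the outcome exists. This condition defines a closed set of runs, on which the outcome is a continuous function. Both players have countably many moves. Hence the game is determined if $A\in\Gamma$ and $\Det(\Gamma)$ holds.
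\end{remark}

A strategy for $\I$ may name different measures in response to different points. The speed required by \eqref{eq:delta} lets us glue these measures together.

\begin{theorem}\label{thm:p1}
If $\I$ has a winning strategy in $G(A,T_0,\epsilon)$, then there is an $S\in P(A)$ with $\|S-T_0\|<\epsilon$.
\end{theorem}

\begin{proof}
Let $T_u$ be the strategy's last move when $\II$ has played $u$, with $T_\emptyset=T_0$. Call $u$ \emph{alive} if $\dist(T_v,Z_v)\ge\delta_{|v|}$ for every initial segment $v\subseteq u$. For each minimal $v$ which is not alive, choose $R_v\in Z_v$ with $\|R_v-T_v\|<\delta_{|v|}$. Put $S_u=T_u$ if $u$ is alive, and $S_u=R_v$ if $u$ extends such a $v$. Then
\[
\|S_\emptyset-T_0\|<\delta_0,\qquad\|S_{u\conc i}-S_u\|<2\delta_{|u|}.
\]
Let $Q_n=\sum_{u\in W_n}\psi_uS_u\in P$. We have
\[
Q_{n+1}-Q_n=\sum_{u\in W_n}\sum_{i<k_n}\psi_{u\conc i}\,(S_{u\conc i}-S_u).
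\]
By \eqref{eq:delta}, the $Q_n$ converge to some $S\in P$ with $\|S-T_0\|<\epsilon$.

Let $K_n$ be the union of the sets $X_u$ over the alive $u\in W_n$. These compact sets decrease. If $u$ extends a minimal $v$ which is not alive, then $\psi_u\mu_{S_u}\le\psi_v\mu_{R_v}=0$. Therefore $\supp Q_m\subseteq K_n$ for all $m\ge n$. For every smooth $g\ge0$ vanishing on $K_n$ it follows that
\[
\int g\,d\mu_S=\mu_{gS}(X)=\lim_m\mu_{gQ_m}(X)=0 .
\]
So $\supp S\subseteq\bigcap_nK_n$.

If $x\in\bigcap_nK_n$, the alive $u$ with $x\in X_u$ form an infinite finitely splitting tree. A branch of this tree gives a run which follows the strategy, satisfies the first condition for $\II$, and has outcome $x$. Since $\I$ wins this run, $x\in A$.
\end{proof}

\begin{theorem}\label{thm:p2}
Suppose $\II$ has a winning strategy in $G(A,T_0,\epsilon)$. Let $\cK\subseteq P$ be compact, with $\|T-T_0\|<\delta_0/2$ for all $T\in\cK$. Then there is a compact $C\subseteq X\setminus A$ which meets $\supp T$ for every $T\in\cK$.
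\end{theorem}

\begin{proof}
Let $D_0=\{T_0\}$. For $n\ge1$ choose a finite $D_n\subseteq D$ such that every element of $\cK$ is at distance less than $\delta_n/2$ from $D_n$. The legal sequences of moves for $\I$ which lie in $\prod_nD_n$ form a compact space. Playing the strategy against such a sequence produces an outcome in $X\setminus A$, which depends continuously on the sequence. Let $C$ be the set of these outcomes. It is compact.

Given $T\in\cK$, choose $T_n\in D_n$ with $\|T_n-T\|<\delta_n/2$. This is a legal sequence, since the $\delta_n$ decrease. In the resulting run $\dist(T_n,Z_{u_n})\ge\delta_n$, so $T\notin Z_{u_n}$. Thus $X_{u_n}$ meets $\supp T$ for every $n$, and the outcome belongs to $\supp T$.
\end{proof}

\begin{corollary}\label{cor:cone}
Assume $\Det(\Gamma)$. Let $A\subseteq X$ be in $\Gamma$ and let $\cK\subseteq P$ be $\sigma$-compact. Then there is a $G_\delta$ set $G$ with $A\subseteq G\subseteq X$ and
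\[
\cK\cap P(G)\subseteq\overline{P(A)}.
\]
\end{corollary}

\begin{proof}
By taking a countable intersection we may assume that $\cK$ is compact. Fix $\epsilon>0$ and let
\[
\cK_\epsilon=\{T\in\cK:\dist(T,P(A))\ge2\epsilon\}.
\]
Cover this compact set by finitely many closed balls which meet it, have radius $\delta_0/3$, and have centers in $D$. If $T_0$ is one of the centers, then $\dist(T_0,P(A))>\epsilon$. By Theorem~\ref{thm:p1}, $\I$ has no winning strategy in $G(A,T_0,\epsilon)$, so $\II$ has one. Applying Theorem~\ref{thm:p2} in each ball, we get a compact $C_\epsilon\subseteq X\setminus A$ which meets the support of every element of $\cK_\epsilon$. Take $G=X\setminus\bigcup_{m\ge1}C_{1/m}$.
\end{proof}

\begin{theorem}\label{thm:hull}
Assume $\Det(\Gamma)$. Every $A\subseteq\R^d$ in $\Gamma$ is contained in a $G_\delta$ set with the same Fourier spectrum.
\end{theorem}

\begin{proof}
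Let $X=[-R,R]^d$ with $R$ a positive integer. Let $\theta\in[0,1]$, $s$ and $t$ be rationals with $\df^\theta A<s<t\le d$. For $P=P_{s,\theta}(X)$ we have $P(A\cap X)=\{0\}$. The set $\cK$ of measures on $X$ with $\|\mu\|_{t,\theta}<\infty$ is $\sigma$-compact in $P$, by Lemma~\ref{lem:basic}(iii). So Corollary~\ref{cor:cone} gives a $G_\delta$ set $G_{R,\theta,s,t}\supseteq A\cap X$ which contains the support of no nonzero element of $\cK$.

Let $G$ be the intersection of the countably many sets
\[
G_{R,\theta,s,t}\cup(\R^d\setminus[-R,R]^d),
\]
taking $G=\R^d$ if there are none. Then $G\supseteq A$ is $G_\delta$. Each measure in $\mathcal M(G)$ is supported in one of the cubes, so $\df^\theta G=\df^\theta A$ for rational $\theta$. Both sides are continuous in $\theta$ by Lemma~\ref{lem:basic}(ii).
\end{proof}

Two examples show the limits of these results.

\begin{example}
One cannot replace $G_\delta$ by $F_\sigma$ in Theorem~\ref{thm:hull}. A dense $G_\delta$ set of Hausdorff dimension $0$ has spectrum identically $0$. By the Baire category theorem, each of its $F_\sigma$ supersets contains a ball.
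\end{example}

\begin{example}
One cannot take $\cK=P$ in Corollary~\ref{cor:cone}. Let $X=[0,1]$, let $P=P_{0,0}(X)$ be the cone of Rajchman measures, and let $A=\mathbb Q\cap X$. Then $P(A)=\{0\}$. But a Borel set which is null for all Rajchman measures is meager \cite{DSR87}, and restrictions of Rajchman measures are Rajchman. So $P(G)\ne\{0\}$ for every $G_\delta$ set $G\supseteq A$.
\end{example}

\section{Coding Games into Digits}\label{sec:digits}

For $B\subseteq2^\omega$, let $G(B)$ be the usual game in which the players alternately play bits, $\I$ moves first, and $\I$ wins if the run is in $B$. A standard coding of integers by bits shows that $\Det(\Gamma)$ is equivalent to the determinacy of these games for $B\in\Gamma$. We will turn an undetermined game into a set of Fourier dimension $0$ whose $G_\delta$ supersets all have dimension $d$.

Our coding gives no control over the first few moves, so we allow $\II$ to start over. Let $\Lambda=\{0,1,2\}\times\{0,1\}$. In a \emph{game on $\Lambda$}, in round $k$ player $\II$ plays $b_k\in\{0,1,2\}$ and then $\I$ plays $a_k\in\{0,1\}$. Let $B^*\subseteq\Lambda^\omega$ be the set of runs with the following property:
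\[
\text{if there is a largest $k$ with $b_k=2$, then }(a_k,b_{k+1},a_{k+1},b_{k+2},\dots)\in B .
\]
We take $B^*$ as the payoff set for $\I$. If $B\in\Gamma$, then $B^*\in\Gamma$.

\begin{lemma}\label{lem:restart}
If $\I$ has a winning strategy for $B^*$ from some position $p\in\Lambda^{<\omega}$, then $\I$ has a winning strategy in $G(B)$. If $\II$ has a winning strategy in the game with payoff $B^*$, then $\II$ has a winning strategy in $G(B)$.
\end{lemma}

\begin{proof}
For the first statement, use the given strategy in the runs in which $\II$ plays $2$ immediately after $p$ and only bits from then on.

Now let $\tau$ be winning for $\II$. Every run by $\tau$ contains a $2$. There must be a position by $\tau$, ending with a $2$, after which $\tau$ never plays $2$ again whatever $\I$ does. Otherwise we could build a run by $\tau$ with infinitely many $2$'s, and that run would be in $B^*$. From this position on, $\tau$ is a winning strategy for $\II$ in $G(B)$.
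\end{proof}

The next lemma says that prescribing a distant digit of $|x|^2$ costs almost nothing.

\begin{lemma}\label{lem:square}
Let $g\in C_c^\infty(\R^d)$, let $\Phi$ be a smooth function on $\R/\Z$ with mean $1$, and let $0\le s<d$. Then
\[
\lim_{N\to\infty}\big\|g(x)\big(\Phi(N|x|^2)-1\big)\big\|_s=0 .
\]
\end{lemma}

\begin{proof}
For $|\lambda|\ge1$, let $h_\lambda$ be the Fourier transform of $g(x)e(\lambda|x|^2)$. The distributional Fourier transform of $e(\lambda|x|^2)$ is a function of constant modulus $|2\lambda|^{-d/2}$. Hence $|h_\lambda|\le C|\lambda|^{-d/2}$. Integrating by parts $m$ times gives $|h_\lambda(\xi)|\le C_m|\lambda|^m\jp{\xi}^{-m}$. Let $r=s/(2m)$, with $m$ so large that
\[
\kappa=(1-r)\frac d2-\frac s2>0 .
\]
Raise the two bounds to the powers $1-r$ and $r$ and multiply. This yields $\jp{\xi}^{s/2}|h_\lambda(\xi)|\le C|\lambda|^{-\kappa}$. The norm in question is therefore at most $C\sum_{n\ne0}|\widehat\Phi(n)|\,|nN|^{-\kappa}$, which tends to $0$.
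\end{proof}

We now set up the coding, which does not depend on $B$. Fix the following smooth nonnegative functions on $\R/\Z$.
\begin{itemize}
\item A partition of unity $\phi_0,\phi_1,\phi_2$, where $\phi_b$ is supported within distance $1/4$ of $b/3$.
\item Functions $\beta_0,\beta_1,\beta_2\le1$ with a common mean $c>0$, where $\beta_b$ is supported at distance less than $1/12$ from $b/3$. Thus $\beta_b$ vanishes on $\supp\phi_{b'}$ when $b'\ne b$.
\item Functions $\Phi_\ell$, $\ell\in\Lambda$, of mean $1$, supported in six pairwise disjoint closed arcs $J_\ell$.
\item Functions $\chi_\ell$, $\ell\in\Lambda$, equal to $1$ on $J_\ell$ and to $0$ on the other five arcs.
\end{itemize}
Let $X=[-1,1]^d$. Let $f_\emptyset\in C_c^\infty(\R^d)$ be nonnegative, supported in $X$, with integral $1$. Let $g_\emptyset\in C_c^\infty(\R^d)$ equal $1$ on $X$. Given positive integers $M_k$ and $N_k$, define for $p\in\Lambda^k$ and $\ell=(b,a)\in\Lambda$
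\[
f_{p\conc\ell}(x)=f_p(x)\,\phi_b(M_kx_1)\,\Phi_\ell(N_k|x|^2),\qquad
g_{p\conc\ell}(x)=g_p(x)\,\chi_\ell(N_k|x|^2).
\]

Put $\gamma=c/6$ and $s_k=d-1/(k+1)$. We choose $M_0,N_0,M_1,N_1,\dots$ in this order. Once $f_p$ and $g_p$ are known for $p\in\Lambda^k$, take $M_k$ so large that
\begin{equation}\label{eq:M}
M_k^{-1/(k+1)}\,w_{d/2}(g_p)\le(\gamma/2)^k\qquad\text{for all }p\in\Lambda^k .
\end{equation}
Then use Lemma~\ref{lem:square} to take $N_k$ so large that
\begin{equation}\label{eq:N}
\sum_{p\in\Lambda^k}\ \sum_{(b,a)\in\Lambda}\big\|f_p(x)\,\phi_b(M_kx_1)\big(\Phi_{(b,a)}(N_k|x|^2)-1\big)\big\|_{s_k}<2^{-k-2}.
\end{equation}

For $p=((b_j,a_j))_{j<k}$, let $F_p$ be the set of $x\in X$ such that, modulo $1$,
\[
M_jx_1\in\supp\phi_{b_j}\quad\text{and}\quad N_j|x|^2\in J_{(b_j,a_j)}\qquad\text{for all }j<k .
\]
The sets $F_p$, $p\in\Lambda^k$, are compact and pairwise disjoint, and $\supp f_p\subseteq F_p$. Let
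\[
Y=\bigcap_k\bigcup_{p\in\Lambda^k}F_p,\qquad Y_p=Y\cap F_p .
\]
Each $x\in Y$ determines a unique run $\pi(x)\in\Lambda^\omega$ such that $x\in F_p$ for all initial segments $p$ of $\pi(x)$. The set $Y$ is compact and $\pi\colon Y\to\Lambda^\omega$ is continuous. On $Y$, the function $g_p$ is the characteristic function of $Y_p$.

\begin{lemma}\label{lem:salem}
Let $\sigma$ be any strategy for $\I$ in a game on $\Lambda$. Then the set $K_\sigma=\{x\in Y:\pi(x)\text{ follows }\sigma\}$ has Fourier dimension $d$.
\end{lemma}

\begin{proof}
Let $\Sigma_k$ be the set of $p\in\Lambda^k$ which follow $\sigma$, and let $\mu_k$ be the measure with density $\sum_{p\in\Sigma_k}f_p$. Since $\phi_0+\phi_1+\phi_2=1$, the density of $\mu_{k+1}-\mu_k$ is
\[
\sum_{p\in\Sigma_k}\sum_{b=0}^2f_p(x)\,\phi_b(M_kx_1)\big(\Phi_{(b,\sigma(p,b))}(N_k|x|^2)-1\big).
\]
By \eqref{eq:N}, $\|\mu_{k+1}-\mu_k\|_{s_k}<2^{-k-2}$. Each $\mu_k$ has a smooth density, and $s_k$ increases to $d$. So there is a measure $\mu$ such that $\mu_k\to\mu$ in $P_{s,0}(X)$ for every $s<d$. The masses of consecutive $\mu_k$ differ by less than $2^{-k-2}$, so $\mu(X)\ge1/2$. For $m\ge k$ the measure $\mu_m$ is supported in the closed set $\bigcup_{p\in\Sigma_k}F_p$, and hence so is $\mu$. Thus $\mu\in\mathcal M(K_\sigma)$.
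\end{proof}

Conversely, any measure with polynomial Fourier decay eventually leaves $\II$ free to make every move.

\begin{lemma}\label{lem:strategy}
Let $H\subseteq\Lambda^\omega$. If $\df\pi^{-1}(H)>0$, then $\I$ has a winning strategy for $H$ from some position $p\in\Lambda^{<\omega}$.
\end{lemma}

\begin{proof}
Take a probability measure $\mu\in\mathcal M(\pi^{-1}(H))$ and $0<s\le d$ with $\|\mu\|_s<\infty$. Suppose $k+1\ge2/s$, $p\in\Lambda^k$ and $n\in\Z\setminus\{0\}$. Let $e_1$ be the first basis vector of $\R^d$. By Lemma~\ref{lem:basic}(i) and \eqref{eq:M},
\[
|\widehat{g_p\mu}(nM_ke_1)|\le w_{d/2}(g_p)\,\|\mu\|_s\,M_k^{-s/2}\le\|\mu\|_s(\gamma/2)^k .
\]
If $x\in Y_p$ and $\beta_b(M_kx_1)>0$, then the move of $\II$ in round $k$ of $\pi(x)$ is $b$. Expanding $\beta_b$ in its absolutely convergent Fourier series, we obtain
\begin{equation}\label{eq:free}
\begin{split}
\mu(Y_{p\conc(b,0)})+\mu(Y_{p\conc(b,1)})&\ge\int g_p(x)\,\beta_b(M_kx_1)\,d\mu(x)\\
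&\ge c\,\mu(Y_p)-C(\gamma/2)^k ,
\end{split}
\end{equation}
where $C$ does not depend on $k$, $p$ or $b$.

Fix $k_0\ge2/s$ such that $C(\gamma/2)^k\le(c/2)\gamma^k$ for all $k\ge k_0$. Call $p\in\Lambda^k$ \emph{heavy} if $\mu(Y_p)\ge\gamma^k$. Since $\gamma\le1/6$, there is a heavy $p_0\in\Lambda^{k_0}$. Suppose $p\in\Lambda^k$ is heavy and $k\ge k_0$. By \eqref{eq:free}, for every $b$ there is an $a$ with
\[
\mu(Y_{p\conc(b,a)})\ge(c/4)\gamma^k\ge\gamma^{k+1}.
\]
So, starting from $p_0$, player $\I$ can keep the position heavy forever. If $z$ is a resulting run, then $\supp\mu$ meets $Y_p$ for every initial segment $p$ of $z$. By compactness $z=\pi(x)$ for some $x\in\supp\mu$. Therefore $z\in H$.
\end{proof}

\begin{theorem}\label{thm:reverse}
Let $B\subseteq2^\omega$ and $A=\pi^{-1}(B^*)$. If $G(B)$ is not determined, then $\df A=0$, and $\df G=d$ for every $G_\delta$ set $G\supseteq A$.
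\end{theorem}

\begin{proof}
Player $\I$ has no winning strategy in $G(B)$, so $\df A=0$ by Lemmas~\ref{lem:restart} and~\ref{lem:strategy}.

Let $G\supseteq A$ be $G_\delta$. The set $Y\setminus G$ is $\sigma$-compact, and hence so is $F=\pi(Y\setminus G)$. Since $A\subseteq G$, the set $F$ is disjoint from $B^*$. Consider the game on $\Lambda$ which $\II$ wins exactly when the run is in $F$. It is determined, because $F$ is $F_\sigma$ \cite{Wolfe}. A winning strategy for $\II$ would keep the run out of $B^*$, and so by Lemma~\ref{lem:restart} it would give $\II$ a winning strategy in $G(B)$. Hence $\I$ has a strategy $\sigma$ all of whose runs avoid $F$. This means that $K_\sigma\subseteq G$, and Lemma~\ref{lem:salem} gives $\df G=d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:hull} is the implication (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is immediate. For (3)$\Rightarrow$(4), let $\df A=0$ and take $G$ as in (3). By Lemma~\ref{lem:basic}(ii),
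\[
\df G\le\df^\theta G=\df^\theta A\le d\theta<d .
\]
Finally, suppose (1) fails. Take $B\in\Gamma$ with $G(B)$ not determined. Then $A=\pi^{-1}(B^*)$ is in $\Gamma$, and $\df A=0$ by Theorem~\ref{thm:reverse}. Let $G\supseteq A$ be Borel. By Borel determinacy and Theorem~\ref{thm:hull}, $G$ lies in a $G_\delta$ set of the same Fourier dimension. That dimension is $d$, by Theorem~\ref{thm:reverse}. So (4) fails.
\end{proof}

\begin{remark}\label{rem:zermelo}
The proof of Theorem~\ref{thm:reverse} uses only elementary analysis and the determinacy of $F_\sigma$ games, so it goes through in Zermelo set theory with choice. In that theory, therefore, the statement that every Borel set of Fourier dimension $0$ lies in a $G_\delta$ set of Fourier dimension $0$ implies Borel determinacy. By Friedman's theorem \cite{Friedman}, the statement is not provable there.
\end{remark}

\section{Applications of the Support Game}\label{sec:app}

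There is a second definition of Fourier dimension in common use, in which the measure need not have its support inside the set. Let $\df^*A$ be the supremum of the $s\in(0,d]$ for which some probability measure $\mu$ with $\|\mu\|_s<\infty$ gives measure $1$ to a Borel subset of $A$, again with $\sup\emptyset=0$. The two dimensions agree on closed sets, but not on $F_\sigma$ sets \cite{EPS}. The support game proves outer regularity for $\df^*$ as well, and this time the analytic case needs no hypothesis.

By a \emph{subcone} of $P_{s,0}(X)$ we mean a closed subset which contains $0$ and is closed under addition and under multiplication by nonnegative smooth functions. We first pass from supports to masses.

\begin{lemma}\label{lem:mass}
Assume $\Det(\Gamma)$. Let $s>0$, let $Q$ be a subcone of $P_{s,0}(X)$, let $\cK\subseteq Q$ be $\sigma$-compact, and let $A\subseteq X$ be in $\Gamma$. Then there is a $G_\delta$ set $G\supseteq A$ with the following property. For all $\mu\in\cK$ and $\epsilon>0$ there are $\mu'\in Q$ and a compact $K\subseteq A$ such that
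\[
\|\mu'-\mu\|_s<\epsilon\quad\text{and}\quad\mu'(K)>\mu(G)-\epsilon .
\]
\end{lemma}

\begin{proof}
Let $P$ consist of the pairs $(\mu,\nu)$ with $\mu\in Q$ and $0\le\nu\le\mu$. Give it the norm $\|\mu\|_s+\|\nu\|_{-1}$, let smooth functions act on both coordinates, and put $\mu_{(\mu,\nu)}=\nu$. We have $\|\nu\|_0=\nu(X)$. So by Lemma~\ref{lem:basic}(iii), every measure on $X$ is in $P_{-1,0}(X)$, and those of mass at most $L$ form a compact set. The relation $\nu\le\mu$ is closed. Hence $P$ is a cone, and $\{(\mu,\nu)\in P:\mu\in\cK\}$ is $\sigma$-compact. Apply Corollary~\ref{cor:cone} to this set to get $G$.

Given $\mu\in\cK$ and $\epsilon>0$, let $\nu$ be the restriction of $\mu$ to a compact subset of $G$ of measure greater than $\mu(G)-\epsilon/2$. Then $(\mu,\nu)\in P(G)$, so there is $(\mu',\nu')\in P(A)$ within $\epsilon/2$ of it. For $K=\supp\nu'$ we have $\mu'(K)\ge\nu'(X)>\nu(X)-\epsilon/2$.
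\end{proof}

\begin{theorem}\label{thm:full}
Suppose that $A\subseteq\R^d$ is analytic, or that $A\in\Gamma$ and $\Det(\Gamma)$ holds. Then $A$ is contained in a $G_\delta$ set $G$ with $\df^*G=\df^*A$.
\end{theorem}

\begin{proof}
Suppose first that $A\in\Gamma$ and $\Det(\Gamma)$ holds. Fix $\df^*A<s<t\le d$ and a closed cube $X$. Let $\cK$ be the set of measures on $X$ with $\|\mu\|_t<\infty$. We will find a $G_\delta$ set $G\supseteq A\cap X$ such that $\mu(X\setminus G)>0$ for every nonzero $\mu\in\cK$. This suffices. We can intersect countably many such sets as in the proof of Theorem~\ref{thm:hull}, and by Lemma~\ref{lem:basic}(i) a smooth cutoff reduces any competing measure to one on a cube.

For a subcone $Q$ of $P_{s,0}(X)$, let $Q'$ consist of the $\mu\in Q$ with the following property: for every $\epsilon>0$ there are $\rho\in Q$ and a compact $K\subseteq A\cap X$ with $\|\rho-\mu\|_s<\epsilon$ and $\rho(X\setminus K)<\epsilon$. This is again a subcone. Put $Q_0=P_{s,0}(X)$ and $Q_{\alpha+1}=Q_\alpha'$, and take intersections at limit ordinals. These are decreasing closed subsets of a separable metric space, so $Q_{\alpha_0}=Q_{\alpha_0}'$ for some countable $\alpha_0$.

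We claim that $Q_{\alpha_0}=\{0\}$. If not, take $\mu_0\in Q_{\alpha_0}$ of mass $1$. Let $K_0=\emptyset$ and $\epsilon_n=2^{-n-2}$. Suppose we have $\mu_n\in Q_{\alpha_0}$ and a compact $K_n\subseteq A\cap X$. Choose a smooth $g$ with $0\le g\le1$, $g=1$ on $K_n$, and $\int_{X\setminus K_n}g\,d\mu_n<\epsilon_n$. Since $(1-g)\mu_n\in Q_{\alpha_0}'$, there are $\rho\in Q_{\alpha_0}$ and a compact $K\subseteq A\cap X$ with
\[
\|\rho-(1-g)\mu_n\|_s<\epsilon_n,\qquad\rho(X\setminus K)<\epsilon_n .
\]
Let $\mu_{n+1}=g\mu_n+\rho$ and $K_{n+1}=K_n\cup K$. Then
\[
\|\mu_{n+1}-\mu_n\|_s<\epsilon_n,\qquad\mu_{n+1}(X\setminus K_{n+1})<2\epsilon_n,\qquad\mu_{n+1}\ge\mu_n|_{K_n}.
\]
The $\mu_n$ converge to some $\mu\in P_{s,0}(X)$ of mass at least $1/2$. As the $K_n$ increase, $\mu\ge\mu_n|_{K_n}$ for every $n$. Moreover $\mu_n(K_n)\to\mu(X)$. So $\mu$ is concentrated on $\bigcup_nK_n\subseteq A$, contradicting $\df^*A<s$. This proves the claim.

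For $\alpha<\alpha_0$, let $G_\alpha$ be given by Lemma~\ref{lem:mass} for $Q_\alpha$, $\cK\cap Q_\alpha$ and $A\cap X$. Let $G=\bigcap_{\alpha<\alpha_0}G_\alpha$. Suppose $\mu\in\cK$ and $\mu(X\setminus G)=0$. If $\mu\in Q_\alpha$ with $\alpha<\alpha_0$, then the $\mu'$ and $K$ of Lemma~\ref{lem:mass} satisfy $\mu'(X\setminus K)<2\epsilon$, so $\mu\in Q_{\alpha+1}$. By induction $\mu\in Q_{\alpha_0}$, and therefore $\mu=0$.

Now let $A$ be analytic. Consider the property of a set that it has measure less than $1$ for every probability measure with $\|\mu\|_s<\infty$. The measures in question form a Borel set, and the relation $\mu(A_y)=1$ is analytic in $(\mu,y)$ when $A_y$ ranges over the sections of an analytic set \cite[29.26]{Kechris}. So the property is $\bP^1_1$ on $\bS^1_1$. By the first reflection theorem \cite[35.10]{Kechris}, an analytic set with this property has a Borel superset with the property. Intersecting over the rational $s\in(\df^*A,d]$, we get a Borel set $B\supseteq A$ with $\df^*B=\df^*A$. Apply the first part of the proof to $B$.
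\end{proof}

The strength in Theorem~\ref{thm:main} thus comes from asking that the whole support lie in $A$. Reflection also applies in part of the spectrum. Let $\theta=1/k$ with $k$ a positive integer, and let $0<s<d\theta$. Then $\|\mu\|_{s,\theta}$ is finite exactly when the $k$-fold convolution power of $\mu$ has finite Riesz energy of order $ks$, and this property passes to restrictions of $\mu$. An analytic set with $\df^\theta A<s$ is therefore null for all such measures, and by reflection so is one of its Borel supersets. Hence, provably in $\zfc$, an analytic set with $\df^\theta A<d\theta$ has a $G_\delta$ superset with the same $\df^\theta$. The sets of Theorem~\ref{thm:reverse} have $\df^\theta A\le d\theta$, so for $k\ge2$ the threshold $d\theta$ is exact.

We close with two problems. Is $d\theta$ also the exact threshold when $\theta$ is not the reciprocal of an integer? And can the loss in the exponent be removed: if $0<s<d$ and a Borel set contains the support of no nonzero measure with $\|\mu\|_s<\infty$, must the same be true of one of its $G_\delta$ supersets?

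\end{document}
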